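# The oracle complexity of tree-submodular minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolmogorov proved that strongly tree-submodular functions on binary trees can be minimized in polynomial time in the value oracle model, and asked what happens on other trees. We determine the query complexity for all trees, up to a subexponential factor. For $n$ copies of a tree whose largest number of children is $k\ge3$, it is $\big(k/(2\sqrt{k-1})\big)^{n+o(n)}$. In particular, $k$-submodular minimization needs exponentially many queries for every $k\ge 3$. We also show that weakly tree-submodular minimization on a fixed tree takes polynomial time exactly when the tree has at most two leaves.

## 1. Introduction

Let $T_1,\dots,T_n$ be rooted trees with node sets $D_i$ and roots $r_i$. Put $D=\prod_iD_i$ and $K=\max_i|D_i|$. Write $\rho$ for tree distance, and $a\preceq b$ if $a$ lies on the path from $b$ to the root. A *leaf* is a node without children.

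For a path $a=a_0,\dots,a_s=b$, define $\sqcap$ and $\sqcup$ by
$$\{a\sqcap b,\ a\sqcup b\}=\{a_{\lfloor s/2\rfloor},a_{\lceil s/2\rceil}\},\qquad a\sqcap b\preceq a\sqcup b .$$
If $a_j$ is the node of the path closest to the root, put $a\wedge b=a_j$ and $a\vee b=a_{s-j}$. All four operations act coordinatewise on $D$.

A function $f:D\to\mathbb R$ is *strongly tree-submodular* if $f(x)+f(y)\ge f(x\sqcap y)+f(x\sqcup y)$ for all $x,y$. It is *weakly tree-submodular* if the same holds with $\wedge,\vee$. On stars rooted at their centres the two notions coincide. For stars with $k$ leaves this is *$k$-submodularity*. Functions are given by a value oracle.

### Previous results

Kolmogorov [1] proved that strongly tree-submodular functions on binary trees can be minimized in time polynomial in $n$ and $K$, using bisubmodular minimization [2]. For weakly tree-submodular functions he proved this for *forks*, which are paths with two leaves attached at the far end. The case of chains is classical. He asked about all other trees, for both classes.

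Huber and Kolmogorov [3] and Fujishige and Tanigawa [4] proved min–max theorems for $k$-submodular functions. Thapper and Živný proved tractability on all trees when $f$ is an explicit sum of terms of bounded arity; see [5]. The oracle questions are recorded as open in [3, 5, 6], and I know of no later resolution. Exponential oracle lower bounds are known for approximate $k$-submodular *maximization* [7, 8]. For minimization, the best general upper bound I know is the elementary $(k/2)^n\,\mathrm{poly}(n)$, obtained by restricting each variable to two random leaves.

### New results

Let $k_i$ be the largest number of children of a node of $T_i$, or $2$ if that number is smaller. Let $k=\max_i k_i$, and let $m$ be the number of $i$ with $k_i\ge3$. Define
$$\gamma(t)=\frac{t}{2\sqrt{t-1}},\qquad \Gamma=\prod_{i=1}^n\gamma(k_i).$$
Then $\gamma(2)=1$, and $\gamma$ increases on $[2,\infty)$. Let $Q$ be the least number of queries with which a randomized algorithm finds, with probability at least $2/3$, a minimizer of every real-valued strongly tree-submodular function on $D$.

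**Theorem 1.** For all rooted trees,
$$\tfrac23\,\Gamma-1\ \le\ Q\ \le\ \Gamma\cdot k^{O(m^{4/5})}\cdot(nK)^{O(1)} .$$
The implied constants are absolute. The upper bound also holds for the expected number of queries of an algorithm that never errs.

For example, the query complexity of $3$-submodular minimization is $(1.0606\ldots)^{n+o(n)}$. The algorithm of Theorem 1 uses exponential computation between queries. For running time we prove a weaker bound, whose base is within a constant factor of optimal.

**Theorem 2.** A strongly tree-submodular function can be minimized deterministically in time $(nK)^{O(1)}\prod_{i:\,k_i\ge3}(1+\sqrt{k_i})$.

For $t\ge3$ we have $1+\sqrt t\le4\gamma(t)\le\gamma(t)^{O(1)}$. Hence polynomial-time minimization is possible **if and only if** $\Gamma$ is polynomially bounded in $nK$. The main theorem of [1] is the case $\Gamma=1$.

**Theorem 3.**

(a) If every $T_i$ has at most two leaves, a weakly tree-submodular $f:D\to\mathbb Z$ with a given bound $|f|\le M$ can be minimized deterministically in time polynomial in $n$, $K$ and $\log M$.

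(b) If a fixed tree $T$ has at least three leaves, minimizing weakly tree-submodular functions on $T^n$ needs $2^{\Omega(n)}$ queries. This holds for randomized algorithms and integer values of size $O(n)$.

We use two standard facts. Submodular set functions can be minimized in strongly polynomial time [9]. We also use Edmonds' *greedy bound* [10]: if $g$ is submodular on the down-sets of a finite poset, the modular function that agrees with $g$ on a maximal chain is at most $g$ everywhere. Logarithms are natural.

## 2. Lower bounds

Fix weights $w_i>0$ and put $d(x,y)=\sum_iw_i\rho(x_i,y_i)$. Let $\varepsilon$ be the smallest positive value of $d(x,z)-d(x,r)$ over $x,z\in D$. Define
$$f_z(x)=\min\{d(x,r),\ d(x,z)-\varepsilon\}.$$

**Lemma 4.** Every $f_z$ is weakly tree-submodular.

*Proof.* Distance to a fixed node is convex along a path, and $a\wedge b$, $a\vee b$ are symmetric about the midpoint of the path from $a$ to $b$. So $d(\cdot,r)$ and $d(\cdot,z)$ are weakly tree-submodular. This gives the inequality when the same term attains the minimum at $x$ and at $y$.

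Otherwise, say $f_z(x)=d(x,r)$ and $f_z(y)=d(y,z)-\varepsilon$. Then
$$d(x,r)-d(x\wedge y,r)=d(x,x\wedge y)=d(y,x\vee y)\ge d(x\vee y,z)-d(y,z).$$
Hence $f_z(x)+f_z(y)\ge d(x\wedge y,r)+d(x\vee y,z)-\varepsilon\ge f_z(x\wedge y)+f_z(x\vee y)$. ∎

We now apply the usual hidden-labeling argument, as in [7]. Suppose $z$ is random and
$$\Pr[d(x,z)\le d(x,r)]\le p\quad\text{for every }x. \tag{1}$$
Outside this event, $f_z(x)=d(x,r)\ge0$, whereas $f_z(z)<0$.

Fix the random choices of a $q$-query algorithm and run it on $d(\cdot,r)$. With probability at least $1-(q+1)p$, the event in (1) fails for all its queries and for its output. In that case the run on $f_z$ is identical, and the output is not a minimizer. So success probability $2/3$ requires $q\ge 2/(3p)-1$.

### The lower bound in Theorem 1

We ignore the coordinates with $k_i=2$. First suppose that each $T_i$ is a star with $k_i$ leaves. Choose the $z_i$ to be independent uniform leaves, and put $w_i=\frac12\log(k_i-1)$. The difference $\rho(x_i,r_i)-\rho(x_i,z_i)$ is $1$ if $x_i=z_i$, and $-1$ otherwise. Therefore
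$$\mathbb E\,e^{d(x,r)-d(x,z)}\le\prod_i\Big(\frac{\sqrt{k_i-1}}{k_i}+\frac{k_i-1}{k_i\sqrt{k_i-1}}\Big)=\frac1\Gamma .$$
Markov's inequality gives (1) with $p=1/\Gamma$.

For general trees, let $B_i\subseteq D_i$ consist of a node with $k_i$ children together with those children. Let $\pi$ be the nearest-point map onto $B_i$, and put $\phi(a)=\rho(a,\pi(a))^2$. Extend each hard function $g$ on $\prod B_i$ by
$$f(x)=g(\pi(x))+C\sum_i\phi(x_i),$$
where $C\ge2(\max g-\min g)$ is one constant for the whole family. One query to $g$ simulates a query to $f$, and minimizers of $f$ are minimizers of $g$. It remains to check that $f$ is strongly tree-submodular.

Call a pair $a,b\in D_i$ *easy* if $\rho(a,b)\le1$ or $a,b\in B_i$. On easy pairs $\pi$ commutes with $\sqcap$ and $\sqcup$, and $\phi(a)+\phi(b)=\phi(a\sqcap b)+\phi(a\sqcup b)$.

For any other pair, write its path as $a_0,\dots,a_s$ with $s\ge2$ and $a_0\notin B_i$. Consider the second differences of $\phi(a_j)$.

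- At an interior node in $B_i$, the second difference is the sum of the two neighbouring values.
- At an interior node at distance $h\ge1$ from $B_i$, the neighbours have distances $h\pm1$, and at most one has distance $h-1$. So the second difference is at least $2$.

Thus the integer sequence $\phi(a_j)$ is convex, and strictly convex at $j=1$. It follows that $\phi(a)+\phi(b)\ge\phi(a\sqcap b)+\phi(a\sqcup b)+1$.

If all pairs $(x_i,y_i)$ are easy, the inequality for $f$ follows from that for $g$. Otherwise the penalty supplies slack at least $C$, which suffices. ∎

When all $k_i$ are equal, we can rescale to $w_i=\varepsilon=1$. The hard $k$-submodular functions then take integer values in $[-1,n]$, so pseudo-polynomial algorithms are also ruled out.

### Proof of Theorem 3(b)

Let $o$ be the branching node closest to the root. The map that sends the ancestors of $o$ to $o$ and fixes all other nodes commutes with $\wedge$ and $\vee$. So we may assume that $o$ is the root.

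Since there are at least three leaves, we can choose two siblings $b_1,b_2$, at depth $h+1$ say, and a child $a$ of the root with $a\not\preceq b_1$ and $a\not\preceq b_2$. Choose the $z_i$ independently from $a,b_1,b_2$ with probabilities proportional to $2h+1,\,1,\,1$. Writing $|\cdot|$ for depth, we have for every $x_i$
$$\mathbb E|z_i|=\frac{4h+3}{2h+3},\qquad \mathbb E|x_i\wedge z_i|\le\frac{2h+1}{2h+3}.$$
So $\rho(x_i,z_i)-|x_i|=|z_i|-2|x_i\wedge z_i|$ has mean at least $1/(2h+3)$ and absolute value at most $h+1$. With unit weights, Hoeffding's inequality gives (1) with $p=2^{-\Omega(n)}$. ∎

## 3. Reduction to stars and proof of Theorem 2

Kolmogorov's descent algorithm starts at $r$. It repeatedly minimizes $f$ over the labelings in which each coordinate either stays fixed or moves to a child. It reaches a global minimizer after $O(K)$ such steps [1, Theorem 4]. This holds for arbitrary trees [1, Section 5].

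Each step is a problem on a product of stars. Minimize out the coordinates whose stars have at most two leaves. Partial minimization preserves the defining inequality, and each value of the resulting function is computable in polynomial time by [1, Theorem 1].

Our bounds are monotone in $m$ and the $k_i$. It therefore suffices to minimize a strongly tree-submodular function $g$ on
$$\prod_{i=1}^m\{0,1,\dots,k_i\},\qquad k_i\ge3,$$
where $0$ is the centre of each star. We normalize $g(0)=0$.

A *literal* is a pair $u=(i,a)$ with $a\ne0$. We identify a labeling with its set of literals, and its *support* is its set of nonzero coordinates. Then $\sqcap$ is intersection, and $\sqcup$ is union with conflicting literals removed. On the subsets of one labeling, $g$ is an ordinary submodular function.

For $u=(i,a)$, let $\sigma_u(z)$ be $1$ if $z_i=a$, $0$ if $z_i=0$, and $-1$ otherwise. For labelings $y,z$ put
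$$y^+=y\sqcap z=\{u\in y:\sigma_u(z)=1\},\qquad y^0=y\sqcap(y\sqcup z)=\{u\in y:\sigma_u(z)\ge0\}.$$
The labeling $z'=y\sqcup(y\sqcup z)$ equals $y$ on the support of $y$ and equals $z$ elsewhere. Applying the defining inequality to $(y,z)$ and to $(y,y\sqcup z)$ gives
$$g(z)+2g(y)\ge g(z')+g(y^+)+g(y^0). \tag{2}$$

It suffices to solve the following problem.

> **Search.** Find $x\ne0$ with $g(x)\le0$, or correctly report that $g\ge0$.

Indeed, given such an $x$, submodular minimization finds a nonempty $y\subseteq x$ that minimizes $g$ over the subsets of $x$. Then (2) gives $g(z')\le g(z)$ for all $z$, so some global minimizer contains $y$. This is the known persistency property [11, 12]. We fix the coordinates of $y$, renormalize, and repeat at most $m$ times.

*Proof of Theorem 2.* We solve Search by treating each support $U\subseteq\{1,\dots,m\}$ separately. Greedily partition $U$ into $I$ and $J$ so that $\prod_Ik_i$ and $\prod_Jk_i$ differ by a factor of at most $k$. We scan two lists: the labelings with support $I$, and those with support $J$.

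Let $a,b$ be the current entries and put $y=a\cup b$. Find $x$ minimizing $g$ subject to $a\subseteq x\subseteq y$, and $x'$ minimizing $g$ subject to $b\subseteq x'\subseteq y$. If $g(x\cap x')<0$, return $x\cap x'$.

Otherwise $g(x)+g(x')\ge g(y)$, and by symmetry we may assume $2g(x)\ge g(y)$. For every $z\supseteq a$ with support $U$, (2) gives
$$g(z)\ge2g(y\cap z)-g(y)\ge2g(x)-g(y)\ge0 .$$
So we discard $a$ and move to the next entry of its list.

When either list is exhausted, $g\ge0$ on all labelings with support $U$. The total number of steps is at most
$$\sum_U2\sqrt k\prod_{i\in U}\sqrt{k_i}=2\sqrt k\prod_i(1+\sqrt{k_i}).\qquad∎$$

## 4. The information needed to create majorities

The query-optimal algorithm keeps a set of candidates and deletes them using linear lower bounds on $g$. These bounds are effective when each coordinate has a majority among its nonzero labels. This section shows that such majorities can be created by reweighting the candidates by a factor of about $\Gamma$.

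The first lemma uses the reverse water-filling construction from rate–distortion theory [13].

**Lemma 5.** Let $\mu$ be a distribution on $\{1,\dots,t\}$ with $\max\mu<1/2$. Then $\mu$ is a convex combination $\sum_a\lambda_a\mu_a$ of distributions such that:

1. $\mu_a(a)=1/2$;
2. $|\log(\mu_a(c)/\mu(c))|\le\log t$ whenever $\mu(c)>0$;
3. $\sum_a\lambda_a\,\mathrm{KL}(\mu_a\|\mu)\le\log\gamma(t)$.

*Proof.* The function $\theta\mapsto\sum_c\min(\mu(c),\theta)-\theta$ vanishes at $0$ and exceeds $1/2$ at $\max\mu$. Choose $\theta\in(0,\max\mu)$ where it equals $1/2$. Then $\theta\ge\theta_0:=1/(2(t-1))$.

Call $a$ *heavy* if $\mu(a)>\theta$. For heavy $a$ put
$$\lambda_a=\frac{\mu(a)-\theta}{1/2-\theta},\qquad \mu_a(a)=\tfrac12,\qquad \mu_a(c)=\min(\mu(c),\theta)\quad(c\ne a).$$
By the choice of $\theta$, both $\lambda$ and each $\mu_a$ are distributions, and $\sum_a\lambda_a\mu_a=\mu$. For non-heavy $c$ we have $\mu_a(c)=\mu(c)$. For heavy $c$, both numbers lie in $[\theta_0,1/2]$. This proves 1 and 2.

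Let $\psi(x,y)=x\log(x/y)-x+y\ge0$. The sum in 3 equals
$$\sum_{c\text{ heavy}}\ \sum_a\lambda_a\psi(\mu_a(c),\mu(c)).$$
The mean $\mu(c)$ minimizes $y\mapsto\sum_a\lambda_a\psi(\mu_a(c),y)$. Replacing it by $\tau=\max(\theta,1/t)$ therefore bounds the sum by
$$\psi(\tfrac12,\tau)+(t-1)\psi(\theta,\tau)\ \le\ \psi(\tfrac12,\tfrac1t)+(t-1)\psi(\theta_0,\tfrac1t)\ =\ \log\gamma(t).$$
The inequality uses $1/t\le\tau<1/2$, and the fact that either $\tau=\theta$ or $\theta_0\le\theta\le\tau=1/t$. ∎

From now on assume $m\ge2$, since smaller cases are solved by enumeration. Put $\eta=1/(64m^3)$. The *bias* of a literal $u$ under a distribution $\nu$ on labelings is $\mathbb E_\nu\sigma_u$.

**Lemma 6.** There is a number $\Lambda=\Gamma\, k^{O(m^{4/5})}$ with the following property. For every distribution $\nu$ and $Z\sim\nu$, there are $2m$ finitely valued random observations whose successive posteriors $\nu=\nu_0,\nu_1,\dots,\nu_{2m}$ of $Z$ satisfy:

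1. under $\nu_{2i-1}$, either coordinate $i$ is identically zero, or some literal $(i,a)$ has positive probability and nonnegative bias;
2. $\Pr[\nu_{2m}(Z)>\Lambda\,\nu(Z)]\le\eta/2$.

*Proof.* Put $L=\log k$ and $\delta=\frac12m^{-1/4}$. For $i=1,\dots,m$ we make two observations, $A_i$ and $B_i$.

Let $\mu$ be the law of $Z_i$ given the earlier observations and given $Z_i\ne0$. If this conditioning has probability zero, or if $\max\mu\ge1/2$, let $A_i$ be constant and put $X_i=0$.

Otherwise apply Lemma 5. Put $X(a,c)=\log(\mu_a(c)/\mu(c))$ when $\mu(c)>0$, and $X(a,0)=0$. Given $Z$ and the past, choose $A_i=a$ with probability $\lambda_ae^{X(a,Z_i)}$, and put $X_i=X(A_i,Z_i)$. Given only the earlier observations, $A_i$ has law $\lambda$. After observing $A_i=a$, the law of $Z_i$ conditioned on being nonzero is $\mu_a$.

In all cases assertion 1 holds, $|X_i|\le L$, and
$$\mathbb E[X_i\mid A_1,B_1,\dots,A_{i-1},B_{i-1}]\le\log\gamma(k_i). \tag{3}$$

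The variable $X_i$ is not itself observed. To obtain concentration we reveal a noisy version of it. Given $Z$, the past and $A_i$, choose $B_i\in\{-1,1\}$ with mean $\delta X_i/L$. By Bayes' rule,
$$\frac{\nu_{2i}(Z)}{\nu_{2i-2}(Z)}\le e^{X_i}\,\frac{1+\delta}{1-\delta}\le e^{X_i+3\delta}.$$

The partial sums of $\delta X_i/L-B_i$ form a martingale for the filtration generated by $Z$ and the observations. By (3), the partial sums of $B_i-\delta\log\gamma(k_i)/L$ form a supermartingale for the filtration generated by the observations alone. All increments have absolute value at most $2$.

By Azuma's inequality, each total exceeds $b=\sqrt{8m\log(4/\eta)}$ with probability at most $\eta/4$. Outside these two events, $\sum_iX_i\le\log\Gamma+2bL/\delta$. So we may take
$$\log\Lambda=\log\Gamma+2bL/\delta+3\delta m=\log\Gamma+O\big(m^{3/4}\sqrt{\log m}\,\log k\big).\qquad∎$$

## 5. The upper bound in Theorem 1

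### 5.1 Random chains

Call a set of labelings *closed* if it contains $0$ and is closed under $\sqcap$ and $\sqcup$. Fix a closed set $S$. A literal is *live* if it occurs in a member of $S$. For live $u$, put
$$R(u)=\bigcap\{z\in S:u\in z\}\in S .$$
These minimal elements are also used in [3, 6]. They satisfy
$$v\in R(u)\ \Longrightarrow\ \sigma_u\le\sigma_v\text{ on }S. \tag{4}$$
Indeed, if $\sigma_u(z)=1$, then $R(u)\subseteq z$. If $\sigma_u(z)=0$, then $z\sqcup R(u)\in S$ contains $u$ and hence $v$, so $\sigma_v(z)\ge0$.

Call a live literal $(i,a)$ *available* for $c\in S$ if $c_i=0$. If $u$ is available, (4) shows that $c\sqcup R(u)=c\cup R(u)$ and that every literal of $R(u)\setminus c$ is available.

We consider chains $0=c^0\subsetneq c^1\subsetneq\dots\subsetneq c^s$ with $c^j=c^{j-1}\sqcup R(v_j)$, where $v_j$ is available for $c^{j-1}$. Necessarily $s\le m$. For a function $h$ with $h(0)=0$, put
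$$\ell_h(z)=\sum_{j=1}^s\big(h(c^j)-h(c^{j-1})\big)\,\sigma_{v_j}(z).$$

**Lemma 7.** Let $\nu$ be a distribution on $S$. Without queries, one can sample such a chain together with a distribution $\nu^*$ so that, if $Z$ is then drawn from $\nu^*$, the following hold.

1. $\ell_g\le g$ on $S$.
2. $\Pr[\nu^*(Z)>\Lambda\nu(Z)]\le\eta/2$.
3. There are a nonrandom initial segment $c^0,\dots,c^{s_0}$ and nonrandom convex weights $\alpha_0,\dots,\alpha_{s_0}$ with $\mathbb E\,\ell_h(Z)=\sum_j\alpha_jh(c^j)$ for all $h$ with $h(0)=0$.
4. If a coordinate is constant under $\nu$, every $c^j$ with $\alpha_j>0$ has that same value in that coordinate.

*Proof.* We maintain a current distribution, initially $\nu$, and the current end $c$ of the chain, initially $0$.

*Extension rule.* While some available literal has nonnegative bias, do the following. Among the available literals of largest bias, choose $v$ with $R(v)$ inclusion-minimal, breaking ties in a fixed way. Append $c\cup R(v)$ to the chain.

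By (4), every $u\in R(v)\setminus c$ also has largest bias. Since $R(u)\subseteq R(v)$, minimality gives $R(u)=R(v)$. Hence
$$\sigma_u=\sigma_v\text{ on }S\quad\text{for all }u\in R(v)\setminus c. \tag{5}$$

Apply the rule at the start. This produces $c^0,\dots,c^{s_0}$. We then run the posterior martingale of Lemma 6, slowed down so that no available literal jumps past bias zero.

*Slowing down.* One transition splits the current posterior as $\sum_o\lambda_o\nu^o$, over the possible outcomes $o$. Treat $\lambda$ as a variable probability vector, with $\sum_o\lambda_o\nu^o$ as the current distribution. While $\lambda$ is not a unit vector, make the following move.

- Choose two positive entries of $\lambda$, and consider transferring mass between them.
- In each of the two directions, find the first point at which an entry vanishes or an available literal reaches bias zero.
- Jump to one of these two points, with the probabilities that preserve the mean of $\lambda$. Then apply the extension rule.

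Both step lengths are positive, because all available literals have negative bias before a move. Each move removes a positive entry of $\lambda$ or extends the chain, so the number of moves is bounded. Since $\lambda$ is a martingale, it ends at each outcome with that outcome's original probability.

Thus the posteriors $\nu_0,\dots,\nu_{2m}$ have the same law as in Lemma 6. Taking $\nu^*=\nu_{2m}$ proves 2.

*Proof of 1.* By Lemma 6(1), no literal on coordinate $i$ is available once the rule has been applied at $\nu_{2i-1}$. So the support of $y=c^s$ contains the support of every $z\in S$. By the greedy bound there are numbers $t_u$, $u\in y$, with $\sum_{u\in x}t_u\le g(x)$ for all $x\subseteq y$ and with equality on the chain. By (2) and (5), for $z\in S$,
$$g(z)\ge g(y^+)+g(y^0)-g(y)\ge\sum_{u\in y}t_u\sigma_u(z)=\ell_g(z).$$

*Proof of 3.* The current distribution is a martingale. So, given the history up to any step, the law of $Z$ is the current distribution. Every $v_j$ with $j>s_0$ has bias exactly zero when it is chosen, and its coefficient in $\ell_h$ is determined at that moment. These terms therefore have expectation zero.

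Let $\beta_1\ge\dots\ge\beta_{s_0}\ge0$ be the biases of $v_1,\dots,v_{s_0}$ under $\nu$. Put $\beta_0=1$ and $\beta_{s_0+1}=0$. Summation by parts gives 3 with $\alpha_j=\beta_j-\beta_{j+1}$.

*Proof of 4.* Let $j\le s_0$. If coordinate $i$ is identically $0$ and $c^j_i\ne0$, then $\beta_j=0$, so $\alpha_j=0$.

If coordinate $i$ is identically $a\ne0$, the other literals on $i$ have bias $-1$ and do not occur in $c^j$. So if $c^j_i\neq a$, the literal $(i,a)$ is available with bias $1$. Then $\beta_{j+1}=1$, and again $\alpha_j=0$. ∎

### 5.2 Testing a pair of coordinates

The Search algorithm *halts* as soon as it queries some $x\ne0$ with $g(x)\le0$. Whenever it evaluates $g$ at $x\sqcap y$ or $x\sqcup y$, it queries both. Unless it halts, we therefore have
$$0\le g(x\sqcap y),\ g(x\sqcup y)\le g(x)+g(y). \tag{6}$$

Let $S\ne\{0\}$ be closed. Query $g(R(u))$ for all live $u$, and let $W$ be the largest value. Unless the algorithm has halted, $W>0$.

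A *pattern* prescribes the values, possibly zero, of two distinct coordinates. A *witness* for a pattern is a labeling $y\in S$ that has the pattern and satisfies $g(y)\le W/(64m)$.

**Lemma 8.** For any pattern, there is a procedure using $\Lambda(mk)^{O(1)}$ expected queries that halts the algorithm, finds a witness, or proves that $g>0$ on all members of $S$ with that pattern.

*Proof.* Let $S'$ initially be the set of members of $S$ with the pattern. While $S'\neq\emptyset$, perform the following round.

- Apply Lemma 7 with $\nu$ uniform on $S'$, and evaluate $g$ along the chain.
- If some $c^j$ is a witness, return it.
- Otherwise delete from $S'$ every $z$ with $\ell_g(z)>0$.

Deleted labelings have $g(z)>0$ by Lemma 7(1), so the procedure is correct. A round uses $O(m)$ queries.

To bound the number of rounds, let $h=\min\{\max\{g,0\},mW\}$. By (6), in a round that does not halt, $g=h$ on the chain and so $\ell_g=\ell_h$.

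If the nonrandom initial segment contains a witness, the procedure ends. Otherwise Lemma 7(3,4) gives $\mathbb E\,\ell_h(Z)>W/(64m)$. Since always $\ell_h\le m^2W$, we get $\Pr[\ell_h(Z)>0]\ge\eta$. With Lemma 7(2), this yields
$$\mathbb E\,\nu\{z:\ell_h(z)>0\}\ \ge\ \frac1\Lambda\Pr\big[\ell_h(Z)>0,\ \nu^*(Z)\le\Lambda\nu(Z)\big]\ \ge\ \frac{\eta}{2\Lambda}.$$

Count $|S'|$ as zero once the procedure ends. Each round then multiplies $|S'|$ by at most $1-\eta/(2\Lambda)$ in conditional expectation. Initially $|S'|\le(k+1)^m$, so the expected number of rounds is $O(\Lambda\eta^{-1}m\log k)$. ∎

### 5.3 An exact algorithm

We use the witnesses to discover new constraints on pairs of coordinates, in the spirit of the strongly polynomial algorithm of [9]. This avoids any dependence on the size of the values of $g$.

Let $P$ be a set of pairs of labels containing $(0,0)$. Put $P_0=P$, and let $P_{s+1}$ consist of all $x\sqcap y$ and $x\sqcup y$ with $x,y\in P_s$. These sets increase, and their union is the closure $\overline P$.

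**Lemma 9.** If $a\ne0$ and $(a,0)\in\overline P$, then $(a,0)\in P_5$.

*Proof.* Suppose $(a,0)\notin P_5$. The operations create no new nonzero labels, so $P$ contains some $(a,b)$, and $b\ne0$. Call a second entry $q$ *foreign* if $q\notin\{0,b\}$. For foreign $q$, neither $(0,q)$ nor $(a,q)$ lies in $P_4$, since joining either with $(a,b)$ gives $(a,0)$.

The set $\{(p,q):q\in\{0,b\}\}\setminus\{(a,0)\}$ is closed, so it cannot contain $P$. Hence $P$ contains some $(a',b')$ with $b'$ foreign, and $a'\notin\{0,a\}$.

Suppose $P_1$ had no pair with exactly one zero entry. Then distinct nonzero members of $P$ would have no zero entries and would differ in both entries. So $P$ would be closed, which is impossible. Thus $P_1$ contains $(0,b)$, or some $(p,0)$ with $p\notin\{0,a\}$. In the latter case $(p,0)\sqcup(a,b)=(0,b)$. Either way, $(0,b)\in P_2$.

The set $\{(0,0)\}\cup\{(p,q):p=a'\text{ or }q=b\}$ is also closed and omits $(a,0)$. So $P$ contains some $(p,q)\ne(0,0)$ with $p\ne a'$ and $q\ne b$. Here $p\ne0$, since otherwise $q$ would be foreign.

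Now $(p,0)\in P_3$, because it equals either $(p,q)$ or $(p,q)\sqcup(0,b)$. Therefore $(0,b')=(p,0)\sqcup(a',b')\in P_4$, a contradiction. ∎

**The Search algorithm.** Maintain a closed set $S\supseteq\{z:g(z)\le0\}$, initially the whole domain. If $S=\{0\}$, report that $g\ge0$. Otherwise perform the following phase.

Compute $W$, and let $u=(i,a)$ be a live literal with $g(R(u))=W$. Apply Lemma 8 to every pattern. Let $P^{jl}$ be the set of value pairs on coordinates $j,l$ for which a witness was found. Every $z$ with $g(z)\le0$, including $z=0$, satisfies $(z_j,z_l)\in P^{jl}$. So
$$S^{\rm new}=\{z\in S:(z_j,z_l)\in\overline{P^{jl}}\text{ for all }j\ne l\}$$
is closed and contains $\{z:g(z)\le0\}$.

*Case 1: $R(u)\notin S^{\rm new}$.* Replace $S$ by $S^{\rm new}$ and continue. Some pattern of $R(u)$ no longer occurs in $S$. So this case arises at most $m^2(k+1)^2$ times.

*Case 2: $R(u)\in S^{\rm new}$.* For each $j\ne i$ we construct $y^j\in S$ with $u\in y^j$ and $y^j_j=R(u)_j$.

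- If $R(u)_j\ne0$, take a witness containing $u$. One exists because $(a,R(u)_j)\in\overline{P^{ij}}$, and it contains all of $R(u)$.
- If $R(u)_j=0$, Lemma 9 expresses $(a,0)$ by a term of depth at most five in members of $P^{ij}$. Evaluate the same term on their witnesses.

Unless the algorithm halts, (6) gives $g(y^j)\le32\cdot W/(64m)$. Now evaluate the intersection of the $y^j$, one at a time. The result is exactly $R(u)$. If the algorithm still did not halt, (6) would give $W=g(R(u))\le W/2$, which is false. So in Case 2 the algorithm halts after $O(m)$ further queries.

Search is therefore solved without error in $\Lambda(mk)^{O(1)}$ expected queries. The reductions of Section 3 multiply this by $(nK)^{O(1)}$. Stopping after three times the bound on the expectation gives the upper bound on $Q$. This completes the proof of Theorem 1. ∎

## 6. Trees with two leaves

We prove Theorem 3(a) by a cutting-plane method. Call $L:D\to\mathbb Q$ *separable* if it is a sum of functions of one variable. For distributions $\mu_i$ on $D_i$, write $L(\mu)$ for the expectation of $L$ under their product. For separable $L$, this is affine in $\mu=(\mu_1,\dots,\mu_n)$. We may assume $M\ge1$.

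**Lemma 10.** Given rational $\mu$, one can compute in polynomial time a labeling $y$ and a separable $L$ such that
$$L\le f\text{ on }D,\qquad L(\mu)\ge f(y),\qquad |L-f(r)|\le2nKM .$$

*Proof.* **Step 1: one tree.** Suppose $T_i$ has two leaves. Name its branching node $0$, and name the nodes of its two arms $1,\dots,A$ and $-1,\dots,-B$. Choose the signs so that
$$m^+:=\sum_{j>0}j\,\mu_i(j)\ \ge\ m^-:=\sum_{j>0}j\,\mu_i(-j).$$
Let $P_i$ be the path from the root to $A$. The vectors below are indexed by the non-root nodes $e$ of $P_i$. For $a\in D_i$, let $\chi(a)$ be the indicator vector of $\{e:e\preceq a\}$.

For $1\le d\le A$ and $j\ge1$, define $w^{d,j}_e=\lfloor(j+e-1)/d\rfloor$ for $e\in\{1,\dots,d\}$, with all other entries zero. This vector is nondecreasing on $1,\dots,d$, and its entries sum to $j$. Put
$$\chi^d(a)=\chi(a)\quad(a\in P_i),\qquad \chi^d(-j)=\chi(0)-w^{d,j}.$$
Then for all $a\in D_i$,
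$$\chi^d(a)+\chi^d(d)=\chi^d(a\wedge d)+\chi^d(a\vee d). \tag{7}$$
This is trivial for $a\in P_i$. For $a=-j$ we have $a\wedge d=0$ and $a\vee d=d-j$. If $j\le d$, then $w^{d,j}$ is the indicator of $\{d-j+1,\dots,d\}$. If $j>d$, then $w^{d,j}-w^{d,j-d}$ is the indicator of $\{1,\dots,d\}$. Both cases give (7).

We next choose a distribution $\lambda$ on $\{1,\dots,A\}$ so that the vectors
$$p=\mathbb E_{d\sim\lambda}\,\mathbb E_{a\sim\mu_i}\,\chi^d(a),\qquad q=\mathbb E_{d\sim\lambda}\,\chi(d)$$
satisfy
$$p,q\text{ are nonincreasing along }P_i,\qquad 0\le p,q\le1,\qquad p_e>0\Rightarrow q_e=1. \tag{8}$$

If $m^-=0$, take $\lambda_A=1$. Otherwise put $w^d=\sum_{j>0}\mu_i(-j)w^{d,j}$, so that $w^d_d>0$. Start with $p=\mathbb E_{\mu_i}\chi$. For $d=A,A-1,\dots,1$, set
$$\lambda_d=\min\Big\{\frac{p_d}{w^d_d},\ 1-\sum_{d'>d}\lambda_{d'}\Big\},\qquad p\leftarrow p-\lambda_dw^d .$$

If $\lambda_d>0$, all entries of $p$ beyond $d$ are already zero. This gives the implication in (8). Since $w^d$ is nondecreasing on $1,\dots,d$, it also shows that $p$ stays nonnegative and nonincreasing.

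If $\sum_d\lambda_d<1$ at the end, then $p$ vanishes on the whole arm. That would give $m^+=m^-\sum_d\lambda_d<m^-$, a contradiction. So $\lambda$ is a distribution. The computation is a triangular elimination, so all numbers have polynomial size.

If $T_i$ has one leaf $d$, take $P_i=D_i$, $\chi^d=\chi$, and $\lambda$ concentrated at $d$. Then (7) and (8) hold as well.

**Step 2: a chain.** Sort the non-root nodes of all the paths $P_i$ by nonincreasing $p+q$, breaking ties by smaller depth. By (8), both $p$ and $q$ are nonincreasing in this order.

The prefixes of the order form a maximal chain $r=c^0,\dots,c^N$ in $P=\prod_iP_i$. Give the $j$th node the weight $f(c^j)-f(c^{j-1})$, and let $t_i$ be the vector of weights on $P_i$.

For $\xi\in(0,1]$, the nodes with $q\ge\xi$ form a prefix, and so define a chain element $c(\xi)$. If $\xi$ is uniform, $c(\xi)_i$ has the distribution $\lambda$ chosen for $T_i$. For $c=c(\xi)$ define
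$$L^c(z)=f(r)+\sum_i\langle t_i,\chi^{c_i}(z_i)\rangle,\qquad L=\mathbb E_\xi\,L^{c(\xi)}.$$
This average has at most $N+1$ distinct terms.

**Step 3: the three properties.** Fix $c=c(\xi)$ and let $F=f-L^c$. On $P$ the function $f$ is submodular in the usual sense. So the greedy bound gives $F\ge0$ on $P$, and $F(c)=0$. By (7),
$$F(z)\ge F(z\wedge c)+F(z\vee c)\ge F(z\vee c),$$
since $z\wedge c\in P$. Iterating $z\mapsto z\vee c$ reaches $P$ within $K$ steps. Hence $F\ge0$ everywhere, and so $L\le f$.

Let $p_{(1)}\ge\dots\ge p_{(N)}$ be the sorted entries of the vectors $p$, with $p_{(0)}=1$ and $p_{(N+1)}=0$. Then
$$L(\mu)=\sum_{j=0}^N\big(p_{(j)}-p_{(j+1)}\big)f(c^j).$$
This is a convex combination, so the best chain element $y$ satisfies $f(y)\le L(\mu)$.

Finally, all weights have absolute value at most $2M$, and $\|\chi^d(a)\|_1\le K$. This gives the bound on $|L-f(r)|$. ∎

*Proof of Theorem 3(a).* Let $\Delta$ be the polytope of all $\mu$, in the coordinates $\mu_i(a)$ with $a\ne r_i$. It has dimension $N'\le nK$, lies in the unit cube, and contains $[0,1/K]^{N'}$.

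Let $z^*$ be a minimizer of $f$, and let $\mu^*$ be the corresponding vertex of $\Delta$. Put
$$\alpha=\frac1{8nKM},\qquad C=(1-\alpha)\mu^*+\alpha\Delta .$$
Then $C$ has volume at least $(\alpha/K)^{N'}$. Every $L$ from Lemma 10 is at most $f(z^*)+\frac12$ on $C$.

We use the central-cut ellipsoid method [14, Theorem 3.2.1]. Suppose every point it queries is separated from a convex set lying in a ball of known radius $R$. It then encloses that set in an ellipsoid of volume at most $v$, in oracle time polynomial in the dimension, $\log R$ and $\log(1/v)$.

Run it with $v=\frac12(\alpha/K)^{N'}$. At a point outside $\Delta$, return a violated inequality of $\Delta$. At a point $\mu\in\Delta$, apply Lemma 10, record $y$, and return the cut $L(\cdot)\le L(\mu)$. If $L$ is constant, then $y$ is a minimizer and we stop.

Suppose no recorded $y$ were a minimizer. By integrality, every call would have $L(\mu)\ge f(z^*)+1$, so every cut would be valid for $C$. This contradicts the volume of $C$. Hence, within the polynomial time bound, the best recorded labeling is a minimizer. ∎

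## References

1. V. Kolmogorov. Submodularity on a tree: unifying $L^\natural$-convex and bisubmodular functions. MFCS 2011. arXiv:1007.1229.
2. S. T. McCormick and S. Fujishige. Strongly polynomial and fully combinatorial algorithms for bisubmodular function minimization. *Math. Program.* 122 (2010).
3. A. Huber and V. Kolmogorov. Towards minimizing $k$-submodular functions. ISCO 2012. arXiv:1309.5469.
4. S. Fujishige and S. Tanigawa. A min-max theorem for transversal submodular functions and its implications. *SIAM J. Discrete Math.* 28 (2014).
5. V. Kolmogorov, J. Thapper and S. Živný. The power of linear programming for general-valued CSPs. *SIAM J. Comput.* 44 (2015). arXiv:1311.4219.
6. H. Hirai and T. Oki. A compact representation for minimizers of $k$-submodular functions. arXiv:1610.00151.
7. S. Iwata, S. Tanigawa and Y. Yoshida. Improved approximation algorithms for $k$-submodular function maximization. SODA 2016.
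8. S. Chen. A tight oracle threshold for $k$-submodular maximization. arXiv:2610.26677.
9. S. Iwata, L. Fleischer and S. Fujishige. A combinatorial strongly polynomial algorithm for minimizing submodular functions. *J. ACM* 48 (2001).
10. S. Fujishige. *Submodular Functions and Optimization*, 2nd ed. Elsevier, 2005.
11. I. Gridchyn and V. Kolmogorov. Potts model, parametric maxflow and $k$-submodular functions. ICCV 2013.
12. Y. Iwata, M. Wahlström and Y. Yoshida. Half-integrality, LP-branching, and FPT algorithms. *SIAM J. Comput.* 45 (2016).
13. V. Erokhin. $\varepsilon$-entropy of a discrete random variable. *Theory Probab. Appl.* 3 (1958).
14. M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
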